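\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\St}{\mathrm{St}}
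\newcommand{\cont}{\mathrm{cont}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[A mod $p$ Jacquet--Langlands correspondence]{A mod $p$ Jacquet--Langlands correspondence over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F=\F_q(\!(t)\!)$, and let $D$ be the central division algebra over $F$ of invariant $1/n$. Using logarithmic top forms on the Drinfeld tower, we construct a left exact functor from smooth mod $p$ representations of $\GL_n(F)$ to smooth mod $p$ representations of $D^\times$, and we prove that it preserves admissibility. Like the classical correspondence, it vanishes on parabolic inductions and takes the Steinberg representation to the trivial one. It carries each Hecke eigenspace of mod $p$ automorphic forms to the corresponding eigenspace for the inner form, so the mod $p$ Jacquet--Langlands transfer is purely local. Every finite dimensional representation of $D^\times$ embeds in its value on an admissible representation. There is no restriction on $n$, on $p$, or on the Hecke eigenvalues.
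\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $F$ be a non-Archimedean local field of residue characteristic $p$, and let $D$ be the central division algebra over $F$ of invariant $1/n$, where $n\ge 2$. With complex coefficients, the Jacquet--Langlands correspondence is a bijection
\[
\left\{\substack{\text{essentially square-integrable}\\ \text{irreducible representations}\\ \text{of }\GL_n(F)}\right\}/\simeq
\quad\longrightarrow\quad
\left\{\substack{\text{irreducible smooth}\\ \text{representations}\\ \text{of }D^\times}\right\}/\simeq .
\]
It takes the Steinberg representation to the trivial one. It extends to Grothendieck groups by sending proper parabolic inductions to zero. It is also compatible with the transfer of automorphic forms between inner forms. One would like to know whether anything with these properties exists for coefficients in $\overline{\F}_p$.

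For $F$ a finite extension of $\Q_p$, the candidate is the functor
\[
\pi\longmapsto \mathrm{H}^i_{\text{\'et}}(\mathbf{P}^{n-1}_{\mathbf{C}_p},\mathcal{F}_\pi)
\]
of Scholze \cite{Sch}. He proves that it takes admissible representations of $\GL_n(F)$ to admissible representations of $D^\times$, and for $n=2$ he compares it with the cohomology of Shimura curves. For later work on this functor and on the representations of $D^\times$ that it produces, see \cite{HM,DLH,Tang,Yi}.

Keisling and Pentland \cite{KP}, motivated by this correspondence, computed the extensions between irreducible mod $p$ representations of $D^\times$. They allow $F$ to be a local function field as well. To our knowledge no Jacquet--Langlands functor has been constructed in that case, and their computation shows an obstacle: the group $\mathrm{H}^1(1+\varpi_D\OO_D,\overline{\F}_p)$ is infinite dimensional. Compact open subgroups no longer have finite dimensional cohomology, and their Iwasawa algebras are not Noetherian. Scholze's finiteness proof needs both properties.

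We construct a correspondence for $F=\F_q(\!(t)\!)$ by changing the coefficients. In characteristic $p$, the role of the Tate twist $\F_p(n-1)$ is played by the sheaf $\Omega^{n-1}_{\log}$ of top forms fixed by the Cartier operator, placed in degree $n-1$. Middle degree cohomology with these coefficients is therefore a space of global sections. Let $(\M_m)_{m\ge0}$ be the Drinfeld tower. For a smooth representation $\pi$ of $\GL_n(F)$ with Pontryagin dual $\pi^\vee$, we set
\[
\JL(\pi)=\varinjlim_m\ \Hom^{\cont}_{\GL_n(F)}\bigl(\pi^\vee,\ \Omega^{n-1}_{\log}(\M_m)\bigr).
\]
This is a smooth representation of $D^\times$, and $\JL$ is left exact.

To state the global part of the result, let $\K$ be a global function field with two rational places $v$ and $\infty$, and with $\K_v=F$. Let $B'$ be a central division algebra of degree $n$ over $\K$ that is split at $\infty$ and has $B'_v=D$. Let $B$ be obtained from $B'$ by exchanging the invariants at $v$ and $\infty$. Fix a level $U$ away from $v$ and $\infty$. We write $\Aa(U)$ for the mod $p$ automorphic forms on $B^\times$ that are trivial at $\infty$, and $\Aa'(U)$ for those on $B'^\times$ that are Steinberg at $\infty$, with arbitrary level at $v$ in both cases (see \S\ref{sec:global}). These are representations of $\GL_n(F)$ and of $D^\times$ respectively.

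\begin{maintheorem}[Theorems \ref{thm:adm}, \ref{thm:values}, \ref{thm:lg}, \ref{thm:infinite} and \ref{thm:onto}]
Let $F=\F_q(\!(t)\!)$ and $n\ge2$. On smooth $\overline{\F}_p$-representations, the functor $\JL$ has the following properties.
\begin{enumerate}
\item If $\pi$ is admissible, then $\JL(\pi)$ is admissible.
\item $\JL$ vanishes on every subrepresentation of a proper parabolic induction, and $\JL(\St\otimes\chi\circ\det)\simeq\chi\circ\Nrd$ for each smooth character $\chi$ of $F^\times$. An irreducible admissible $\pi$ with $\JL(\pi)\ne0$ is supercuspidal or a twist of $\St$.
\item There is a $D^\times$- and Hecke-equivariant isomorphism $\JL(\Aa(U))\simeq\Aa'(U)$. For each system $\phi$ of Hecke eigenvalues, it restricts to an isomorphism
\[
\JL\bigl(\Aa(U)[\phi]\bigr)\simeq\Aa'(U)[\phi].
\]
This representation is infinite dimensional whenever $\Aa(U)[\phi]\neq0$.
\item Every finite dimensional smooth representation of $D^\times$ embeds in $\JL(\pi)$ for some admissible $\pi$.
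\end{enumerate}
\end{maintheorem}

By (3), the representation of $D^\times$ on a Hecke eigenspace depends only on the representation of $\GL_n(F)$ on the corresponding eigenspace. The isomorphism is exact: there is no error term, no multiplicity, and no genericity condition on $\phi$. Together, (2) and (3) show that no nonzero eigenspace can be built from finitely many constituents of parabolic inductions (Corollary \ref{cor:ss}). By (4), all of the extensions classified in \cite{KP} for this $D$ occur inside the correspondence.

We do not treat $p$-adic fields, or invariants other than $\pm1/n$ (the opposite algebra has an isomorphic unit group). We also do not determine $\JL(\pi)$ for an individual supercuspidal $\pi$.

Several of the ideas have precedents. Spaces of maps from a dual representation to forms or cohomology on the Drinfeld tower are studied for $\GL_2(\Q_p)$ in \cite{DLB,CDN1}. Logarithmic forms on Drinfeld's space were related to harmonic cochains by Gekeler and Reversat \cite{GR} for $n=2$, and to Steinberg representations over $p$-adic fields in \cite{IS,CDN2}. Our proof of (1) is a version of the Cartan--Serre--Kiehl argument that involves no group cohomology. For (3) we uniformize one variety at two places, as in work on the Jacquet--Langlands isogeny \cite{PW}. The uniformization at $v$ is used as in \cite{Sch}, and the one at $\infty$ turns logarithmic forms back into automorphic forms.

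In \S\ref{sec:prelim} we collect the facts that we need about the tower. In \S\ref{sec:adm} we define $\JL$ and prove (1). In \S\ref{sec:values} we prove (2), after finding the logarithmic forms on Drinfeld's space that have relatively compact orbits. In \S\ref{sec:global} we prove (3) and (4).

\subsection{Notation}
From now on $F=\F_q(\!(t)\!)$, with ring of integers $\OO_F$ and normalized valuation $\nu$. We let $C$ be the completion of an algebraic closure of $F$, and $k$ its residue field. We put $r=n-1$ and $G=\GL_n(F)$, and we let $T^1$ be the diagonal torus of $\SL_n(F)$.

We write $\varpi_D$ for a uniformizer of $D$, and $D^1$ for the kernel of the reduced norm. We set $I_0=\OO_D^\times$ and $I_m=1+\varpi_D^m\OO_D$ for $m\geq1$. These subgroups are normal in $D^\times$.

Representations are smooth, with coefficients in $\F_p$ or in $E=\overline{\F}_p$. In both cases $\pi^\vee=\Hom_{\F_p}(\pi,\F_p)$, a profinite group with the contragredient action. A representation over $E$ is admissible if its invariants under each compact open subgroup are finite dimensional over $E$.

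\section{Preliminaries}\label{sec:prelim}

\subsection{Structure of the Drinfeld tower}\label{sec:tower}
Let $\HH\subset\mathbf{P}^r_C$ be the complement of the $F$-rational hyperplanes, with coordinates $z_i=x_i/x_0$ for $1\le i\le r$. It is connected. It is an increasing union of $\GL_n(\OO_F)$-stable affinoids $\HH(j)$, each relatively compact in the next \cite[\S1]{SS}.

The space $\HH$ has a $G$-equivariant strictly semistable formal model $\mathfrak{H}$ over $\OO_F$ \cite{Mus,Gen}. The closed strata $Y_\tau$ of its special fiber are indexed by the simplices $\tau$ of the building of $\PGL_n(F)$. Each $Y_\tau$ is a smooth projective rational variety of dimension $r-\dim\tau$. We let $W_0\subset\HH$ be the affinoid lying over a closed chamber. Every quasi-compact open subset of $\HH$ is covered by finitely many $\SL_n(F)$-translates of $W_0$.

The Drinfeld tower $(\M_m)_{m\ge0}$ consists of smooth rigid spaces over $C$, with a left action of $G$ and a commuting right action of $D^\times$. See \cite{Dri}, and \cite{Gen,Hau} for equal characteristic. We use the following properties.
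\begin{itemize}
\item[(D1)] $\M_0=\HH\times\Z$, and $\M_m\to\M_0$ is finite \'etale and Galois with group $I_0/I_m$. The group $G$ acts on $\HH$ by projective transformations, and $D^\times$ acts trivially on $\HH$. They translate $\Z$ by $\nu\circ\det$ and $\nu\circ\Nrd$.
\item[(D2)] $G$ acts continuously: each affinoid has an open stabilizer, which acts continuously on its functions.
\item[(D3)] Compatibly in $m$, we have $\pi_0(\M_m)\simeq F^\times/\Nrd(I_m)$, with $G$ acting by $\det$ and $D^\times$ by $\Nrd$.
\end{itemize}
Property (D3) is Strauch's theorem \cite{Str}, carried over by the isomorphism between the two towers \cite{FGL}. We only need it in Theorem \ref{thm:values}(2) and (3). In some conventions $G$ acts on $\HH$ through $g\mapsto{}^tg^{-1}$, which affects none of the arguments.

\subsection{Logarithmic forms}
Let $X$ be one of the spaces above. The space $\Omega^r(X)$ of top forms is a Fr\'echet space over $C$. If $y_1,\dots,y_r$ are invertible \'etale coordinates on an affinoid, put $\dlog y=\dlog y_1\wedge\dots\wedge\dlog y_r$. Every top form there is uniquely a sum $\sum_a h_a^p\,y^a\dlog y$ over $a\in\{0,\dots,p-1\}^r$, and the Cartier operator is given by
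\begin{equation}\label{eq:cartier}
\Car\Bigl(\sum_a h_a^p\,y^a\dlog y\Bigr)=h_0\dlog y .
\end{equation}
It does not depend on the coordinates. It is additive and continuous, it commutes with \'etale pullback, and $\Car(c\eta)=c^{1/p}\Car(\eta)$ for $c\in C$. We set
\[
\Omega^r_{\log}(X)=\{\eta\in\Omega^r(X):\Car\eta=\eta\}.
\]
This is a closed $\F_p$-subspace, which is in general not discrete. We let $g\in G$ act on forms by $(g^{-1})^*$, and $\delta\in D^\times$ by $\delta^*$.

\subsection{Representations of \texorpdfstring{$\GL_n(F)$}{GLn(F)}}
The Steinberg representation $\St$ is the space of locally constant $\F_p$-valued functions on the flag variety of $G$, modulo the sum of the functions coming from partial flag varieties. It is irreducible, even under $\SL_n(F)$ \cite{GK}. By Borel and Serre \cite[Th\'eor\`eme 5.6]{BS}, it is the top compactly supported cohomology of the building. Dually,
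\begin{equation}\label{eq:BS}
\St^\vee\simeq Z,
\end{equation}
where $Z$ is the group of locally finite $r$-cycles on the building with coefficients in $\F_p$.

An irreducible admissible representation over $E$ is supercuspidal if it is not a subquotient of a representation induced from an irreducible admissible representation of a proper Levi subgroup.

\begin{lemma}\label{lem:AHV}
Let $\pi$ be an irreducible admissible representation of $G$ over $E$ that is neither supercuspidal nor a twist of $\St$. Then $\pi$ embeds in a representation induced from a proper parabolic subgroup.
\end{lemma}

\begin{proof}
It is enough to find a nonzero Jacquet module of $\pi$ for a proper parabolic subgroup. Write $\pi=I_G(P,\sigma,Q)$ as in \cite[\S1.1]{AHV}. By \cite[Theorem 1.1]{AHV}, the Jacquet module for a standard parabolic $P_1$ is nonzero if $P_1\supset P$ and $\langle P_1,Q\rangle\supset P(\sigma)$.

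If $P(\sigma)\ne G$, take $P_1=P(\sigma)$. If $P(\sigma)=G$, the simple roots of the Levi subgroup of $P$ are orthogonal to the others \cite[\S2.4]{AHV}. Hence $P$ is $G$ or the Borel subgroup. Our hypothesis excludes $P=G$, and it then excludes $Q=P$. So we can take the proper parabolic $P_1$ whose simple roots are complementary to those of $Q$.
\end{proof}

\section{Construction and admissibility}\label{sec:adm}

\begin{definition}
For a smooth representation $\pi$ of $G$, put
\[
\mathcal{S}_m(\pi)=\Hom^{\cont}_G\bigl(\pi^\vee,\Omega^r(\M_m)\bigr),\qquad
\JL_m(\pi)=\Hom^{\cont}_G\bigl(\pi^\vee,\Omega^r_{\log}(\M_m)\bigr),
\]
where $\Hom^{\cont}$ means continuous additive maps. Let $\JL(\pi)=\varinjlim_m\JL_m(\pi)$.
\end{definition}

If $\pi$ is an $E$-vector space, then so is $\JL(\pi)$, by functoriality. Galois descent gives $\JL(\pi)^{I_m}=\JL_m(\pi)$, so $\JL(\pi)$ is a smooth representation of $D^\times$. The functor $\JL$ is left exact. It also commutes with arbitrary intersections of subrepresentations $\pi_i\subset\pi$, because the annihilator of $\bigcap_i\pi_i$ in $\pi^\vee$ is the closure of the sum of the annihilators of the $\pi_i$.

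The next lemma says that an equivariant map is determined by a fixed finite amount of data, whatever the representation is.

\begin{lemma}\label{lem:finite}
For each $m$ there are a compact open subgroup $K\subset G$ and continuous $C$-linear forms $\ell_1,\dots,\ell_s$ on $\Omega^r(\M_m)$ with the following property. Let $\pi$ be smooth, let $e:\pi\to\pi^K$ be a linear projection, and let $f\in\mathcal{S}_m(\pi)$. If $\ell_i(f(\lambda\circ e))=0$ for all $i$ and all $\lambda\in(\pi^K)^\vee$, then $f=0$.
\end{lemma}

\begin{proof}
Choose $j$ with $\HH(j)\supset W_0$. Let $W\subset W'$ be the preimages in $\M_m$ of $\HH(j)\times\{0\}$ and $\HH(j+1)\times\{0\}$. By (D2) we can choose $\GL_n(\OO_F)$-invariant ultrametric Banach norms on $\Omega^r(W)$ and $\Omega^r(W')$. Put $\|f\|_W=\sup_{\lambda\in\pi^\vee}\|f(\lambda)\|_W$, and define $\|f\|_{W'}$ in the same way. These are finite because $\pi^\vee$ is compact.

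Cover $W'$ by finitely many translates $g_iW$. By Tate acyclicity and the open mapping theorem, there is a constant $c\geq1$ with $\|\eta\|_{W'}\le c\max_i\|g_i^*\eta\|_W$ for all $\eta\in\Omega^r(\M_m)$. The image of $f$ is stable under $G$, so
\begin{equation}\label{eq:cocompact}
\|f\|_{W'}\le c\,\|f\|_W .
\end{equation}

Put $\epsilon=1/(2c)$. Since $W$ is relatively compact in $W'$, restriction $\Omega^r(W')\to\Omega^r(W)$ is a limit of operators of finite rank \cite{Kie}. Choose such an operator $P=\sum_{i=1}^s\ell_i(\cdot)\eta_i$ within $\epsilon$ of the restriction map. By (D2), there is an open subgroup $K\subset\GL_n(\OO_F)$ with $\|(g-1)P\|\le\epsilon$ for all $g\in K$. It follows that
\begin{equation}\label{eq:small}
\|g\eta-\eta\|_W\le\epsilon\|\eta\|_{W'}\qquad(g\in K,\ \eta\in\Omega^r(W')).
\end{equation}
None of these choices depends on $\pi$.

Now $\pi^\vee$ is the direct sum of the annihilator of $\pi^K$ and the subgroup of functionals $\lambda\circ e$. The first summand is the closure of the group generated by the $(g-1)\mu$, for $g\in K$ and $\mu\in\pi^\vee$. By \eqref{eq:small}, the values of $f$ on it have norm at most $\epsilon\|f\|_{W'}$ on $W$. The values of $f$ on the second summand are killed by $P$, so they satisfy the same bound. By \eqref{eq:cocompact} we get $\|f\|_W\le\frac12\|f\|_W$, so all values of $f$ vanish on $W$. The $G$-translates of $W$ cover $\M_m$, and hence $f=0$.
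\end{proof}

\begin{theorem}\label{thm:adm}
Let $K$ and $s$ be as in Lemma \ref{lem:finite}. For every admissible representation $\pi$ of $G$ over $E$,
\[
\dim_E\JL(\pi)^{I_m}\le s\cdot\dim_E\pi^K .
\]
In particular $\JL(\pi)$ is admissible.
\end{theorem}

\begin{proof}
Let $R=E\,\widehat\otimes_{\F_p}C$. Its elements are the sums $\sum_j a_j\otimes c_j$, where $(a_j)$ is a fixed $\F_p$-basis of $E$ and $c_j\to0$. Thus $R=\Hom^{\cont}(E^\vee,C)$. Let $\sigma$ be the automorphism $a\otimes c\mapsto a\otimes c^{1/p}$ of $R$. Then $R^\sigma=E$.

We claim that $R$ has no nonzero proper ideal stable under $\sigma$. Indeed, $R$ is the ring of continuous $C$-valued functions on the profinite set of embeddings $E\to C$. A nonzero ideal contains the indicator function of a nonempty compact open subset. The map $\sigma$ translates such subsets by Frobenius, whose orbits are dense. So finitely many translates cover the whole set, and a stable ideal contains $1$.

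The space $\mathcal{S}_m(\pi)$ is an $R$-module, with $E$ acting through $\pi$ and $C$ acting on forms. The defining sums converge because multiplication by $a_j$ does not increase the norm of $f$ on any affinoid. We have $\Car(xf)=\sigma(x)\Car(f)$ for $x\in R$, and $\JL_m(\pi)$ is the set of fixed points of $\Car$.

Let $f_1,\dots,f_l\in\JL_m(\pi)$ be linearly independent over $E$. We show by induction on $l$ that they are linearly independent over $R$. Suppose that there is a nonzero relation. By induction its first coefficient is nonzero. The first coefficients of all relations form a $\sigma$-stable ideal, so there is a relation $f_1+\sum_{i>1}x_if_i=0$. Applying $\Car-1$ gives $\sum_{i>1}(\sigma(x_i)-x_i)f_i=0$. By induction again, all $x_i$ lie in $R^\sigma=E$, which is a contradiction.

Take the projection $e$ in Lemma \ref{lem:finite} to be $E$-linear. The lemma then gives an injective $R$-linear map
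\[
\mathcal{S}_m(\pi)\longrightarrow\Hom^{\cont}\bigl((\pi^K)^\vee,C\bigr)^s\simeq R^{\,s\dim_E\pi^K}.
\]
Over a nonzero commutative ring, $R^l$ embeds in $R^N$ only if $l\le N$. This proves the bound.
\end{proof}

\section{Values on irreducibles}\label{sec:values}

\subsection{Invariant forms}
Call a set of forms bounded if it is bounded on each affinoid. The image of an element of $\mathcal{S}_m(\pi)$ is compact and $G$-stable, so every form in it has a bounded orbit. Put
\[
\eta_0=\dlog z_1\wedge\dots\wedge\dlog z_r\in\Omega^r_{\log}(\HH).
\]
This form vanishes nowhere, and it is fixed by the diagonal torus of $G$.

\begin{lemma}\label{lem:invariant}
Let $\eta\in\Omega^r(\M_m)$.
\begin{enumerate}
\item If $\eta$ is fixed by $T^1$, then $\eta/\eta_0$ is constant on each connected component.
\item If $\eta$ is fixed by a root subgroup of $G$ and its $G$-orbit is bounded, then $\eta=0$.
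\end{enumerate}
\end{lemma}

\begin{proof}
For a function $h$ on $\M_m$, write
\[
\prod_{\delta\in I_0/I_m}(X-\delta^*h)=X^N+a_1(h)X^{N-1}+\dots+a_N(h).
\]
The $a_i(h)$ are functions on $\M_0$, they are homogeneous of degree $i$ in $h$, and their formation commutes with $G$. For each $i$ and each $c\in F^\times$, the group $T^1$ contains an element that multiplies $z_i$ by $c^n$ and fixes the other coordinates.

For (1), take $h=\eta/\eta_0$. Then the $a_i(h)$ are fixed by $T^1$. A small polydisc around a point of $\HH$ meets the $T^1$-orbit of that point in a set containing a product of $r$ infinite compact sets. So $a_i(h)$ is constant on the polydisc, and hence on that copy of $\HH$. Thus $h$ takes finitely many values on each component, and is constant there.

For (2), all root subgroups are conjugate, so we may assume that $\eta$ is fixed by the translations $z_1\mapsto z_1+c$ with $c\in F$. Write $\eta=h\,dz_1\wedge\dots\wedge dz_r$. Then the $a_i(h)$ are fixed by these translations. If we fix $z_2,\dots,z_r$, then $z_1$ ranges over the complement of $F+Fz_2+\dots+Fz_r$ in the affine line. This is the complement of a compact subset of $\mathbf{P}^1$, so it is connected. By the identity theorem, $a_i(h)$ is independent of $z_1$.

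Let $g\in T^1$ multiply $z_1$ by $t^{-n}$ and fix the other coordinates. Then $(g^j)^*\eta=h_j\,dz_1\wedge\dots\wedge dz_r$, where
\[
a_i(h_j)=t^{-nij}a_i(h).
\]
The $h_j$ are bounded as $j\to\infty$. Therefore every $a_i(h)$ is zero, and $h=0$.
\end{proof}

\subsection{Logarithmic forms on Drinfeld's space}
Let $\omega$ be the line bundle of top forms with logarithmic poles on the semistable model $\mathfrak{H}$, pulled back to $\OO_C$. It defines a $G$-invariant metric on top forms on $\HH$. We write $\|\eta\|\in[0,\infty]$ for the supremum norm. The special fiber is reduced, so the forms with $\|\eta\|\le1$ are the sections of $\omega$. Such a form has a reduction $\bar\eta$ on the special fiber.

Once the vertices of a simplex $\tau$ are ordered, the iterated Poincar\'e residue identifies $\omega|_{Y_\tau}$ with the sheaf of top forms on $Y_\tau$ with logarithmic poles along the smaller strata. For a chamber $\tau$, the stratum $Y_\tau$ is a point, and $\bar\eta$ has a residue in $k$. It is alternating in the order of the vertices. So we obtain a locally finite $r$-chain $\res\eta$ on the building, which depends $G$-equivariantly on $\eta$.

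\begin{lemma}\label{lem:res}
Suppose that $\|\eta\|\le1$.
\begin{enumerate}
\item The chain $\res\eta$ is a cycle.
\item If $\bar\eta\ne0$, then $\res\eta\ne0$.
\item We have $\|\Car\eta\|\le1$ and $\res(\Car\eta)=(\res\eta)^{1/p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the residue theorem on the curves $Y_\tau$, for $\tau$ of dimension $r-1$.

For (2), choose $\tau$ maximal such that $\bar\eta|_{Y_\tau}\ne0$. This restriction vanishes on all smaller strata as a section of $\omega$, so it is a nonzero regular top form on $Y_\tau$. A smooth projective rational variety with such a form is a point. Hence $\tau$ is a chamber.

For (3), the inequality can be tested at the generic points of the special fiber. There the model is smooth, and \eqref{eq:cartier} holds over the perfect ring $\OO_C$. So $\Car$ preserves integral forms and reduces to the Cartier operator of each component. The latter commutes with Poincar\'e residues, and at a point it is the $p$th root.
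\end{proof}

\begin{proposition}\label{prop:steinberg}
Let $\Lambda\subset\Omega^r_{\log}(\HH)$ be the closure of the subgroup generated by $G\eta_0$. Then $\Lambda$ is compact, and $\res$ is an isomorphism $\Lambda\simeq Z\simeq\St^\vee$. Every compact $\SL_n(F)$-stable subgroup of $\Omega^r_{\log}(\HH)$ is contained in $\Lambda$.
\end{proposition}

\begin{proof}
For nonzero $F$-linear forms $l_0,\dots,l_r$, the form $\dlog(l_1/l_0)\wedge\dots\wedge\dlog(l_r/l_0)$ depends continuously on the corresponding $n$-tuple of hyperplanes. These tuples form a compact set, so $G\eta_0$ is relatively compact. The group $\Omega^r(\HH)$ is complete, is killed by $p$, and has a basis of open subgroups. The image of $\Lambda$ in each discrete quotient is therefore finite, and $\Lambda$ is compact.

Let $N\ne0$ be any compact $\SL_n(F)$-stable subgroup of $\Omega^r_{\log}(\HH)$. The translates of $W_0$ cover $\HH$, so the supremum of $\|\cdot\|$ on $N$ equals the supremum of the norm on $W_0$. By compactness it is attained on $W_0$ by some $\eta\in N$, and it equals $|a|$ for some $a\in C^\times$.

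The form $\eta/a$ has nonzero reduction, so it has nonzero residue by Lemma \ref{lem:res}(2). By Lemma \ref{lem:res}(3), the form $\Car(\eta/a)=\eta/a^{1/p}$ has norm at most $1$ and nonzero residue. Its norm is then exactly $1$. This gives $|a|^{1-1/p}=1$, that is, $|a|=1$.

Thus $\res$ is defined on $N$, and it is continuous and nonzero. It takes values in $Z$, by Lemma \ref{lem:res}(1) and (3). Its kernel is again a compact stable subgroup, and on a nonzero such subgroup $\res$ cannot vanish. So $\res$ is injective on $N$.

For $N=\Lambda$, the image is a nonzero closed $G$-stable subgroup of $Z$. It is all of $Z$, by \eqref{eq:BS} and the irreducibility of $\St$. For general $N$, the map $\res$ is injective on $N+\Lambda$ and already surjective on $\Lambda$. Hence $N\subset\Lambda$.
\end{proof}

\begin{corollary}\label{cor:levelzero}
Let $G_1$ be a closed subgroup of $G$ containing $\SL_n(F)$, and let $\pi$ be a smooth representation of $G_1$. Then, functorially in $\pi$,
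\[
\Hom^{\cont}_{G_1}\bigl(\pi^\vee,\Omega^r_{\log}(\HH)\bigr)\simeq\Hom_{G_1}(\St,\pi).
\]
\end{corollary}

\begin{proof}
Any map on the left has image in $\Lambda\simeq\St^\vee$. Now apply Pontryagin duality.
\end{proof}

\subsection{Computing the functor}
We can now prove part (2) of the main theorem.

\begin{theorem}\label{thm:values}
Let $\pi$ be a smooth representation of $G$ over $E$.
\begin{enumerate}
\item If $\pi\subset\Ind_P^G\sigma$, for a proper parabolic subgroup $P$ and a smooth representation $\sigma$ of its Levi quotient, then $\JL(\pi)=0$.
\item We have $\JL(\pi)^{D^1}\simeq\Hom_{\SL_n(F)}(\St,\pi)$, compatibly with the actions of $D^\times/D^1=F^\times=G/\SL_n(F)$.
\item We have $\JL(\St\otimes\chi\circ\det)\simeq\chi\circ\Nrd$ for each smooth character $\chi:F^\times\to E^\times$.
\item If $\pi$ is irreducible admissible and $\JL(\pi)\ne0$, then $\pi$ is supercuspidal or a twist of $\St$.
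\end{enumerate}
\end{theorem}

\begin{proof}
For (1), left exactness reduces us to $\pi=\Ind_P^G\sigma$. The functionals $\varphi\mapsto\lambda(\varphi(g))$, with $\lambda\in\sigma^\vee$ and $g\in G$, generate a dense subgroup of $\pi^\vee$. Each is fixed by a conjugate of the unipotent radical of $P$. By Lemma \ref{lem:invariant}(2), every element of $\JL_m(\pi)$ kills them.

For (2), properties (D1) and (D3) give $\M_m/D^1=\HH\times F^\times/\Nrd(I_m)$. The group $G$ permutes the components transitively, with stabilizer $G_m=\det^{-1}(\Nrd I_m)$. Restricting to one component and using Corollary \ref{cor:levelzero}, we get
\[
\JL_m(\pi)^{D^1}\simeq\Hom_{G_m}(\St,\pi).
\]
If $\Nrd\delta=\det g$, then $\delta$ and $g$ act in the same way on the set of components. So $\delta$ acts on the right side by $u\mapsto gug^{-1}$. Finally, $\St$ is generated under $\SL_n(F)$ by one vector. Hence each $\SL_n(F)$-equivariant map $\St\to\pi$ is $G_m$-equivariant for large $m$.

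For (3), let $\pi=\St\otimes\chi\circ\det$. Under $\SL_n(F)$, the dual $\pi^\vee$ is a product of copies of $\Lambda$. Moreover $\Lambda$ is topologically generated under $\SL_n(F)$ by the $T^1$-fixed vector $\eta_0$. By Lemma \ref{lem:invariant}(1) and (D3), every $T^1$-fixed form on $\M_m$ is fixed by $D^1$. The $D^1$-fixed forms are a closed $G$-stable subspace, so $D^1$ acts trivially on $\JL(\pi)$.

Lemma \ref{lem:invariant}(1) also gives $\Lambda^{T^1}=\F_p\eta_0$. Therefore $\Hom_{\SL_n(F)}(\St,\St)=\F_p$, and $\Hom_{\SL_n(F)}(\St,\pi)$ is the character $\chi$. Now (3) follows from (2).

Part (4) follows from (1) and Lemma \ref{lem:AHV}.
\end{proof}

\section{Local-global compatibility}\label{sec:global}

\subsection{Automorphic forms}
Let $\K$ be a global function field with constant field $\F_q$. Let $v\neq\infty$ be places of degree one, and identify $\K_v$ with $F$. Let $B'$ be a central division algebra of degree $n$ over $\K$ that is split at $\infty$ and has invariant $1/n$ at $v$. Let $B$ be the division algebra with these two invariants exchanged.

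We identify $B_v^\times$ with $G$ and $B_v'^\times$ with $D^\times$. The adelic points of $B^\times$ and $B'^\times$ away from $v$ and $\infty$ form one group $H$. We put $G_\infty=B'^\times_\infty/\K_\infty^\times\simeq\PGL_n(\K_\infty)$. We write $\HH_\infty$, $\St_\infty$, $Z_\infty$ and $C_\infty$ for the analogues of $\HH$, $\St$, $Z$ and $C$ at $\infty$.

For a compact open subgroup $U\subset H$, the spaces
\[
Y_U=B^\times\backslash(G\times H/U),\qquad Y'_U=B'^\times\backslash(G_\infty\times D^\times\times H/U)
\]
are compact. We define
\[
\Aa(U)=C^\infty(Y_U,E),\qquad\Aa'(U)=\Hom_{G_\infty}\bigl(\St_\infty,C^\infty(Y'_U,E)\bigr).
\]
These are admissible representations of $G$ and $D^\times$, with commuting actions of the Hecke algebra of $U$. By \eqref{eq:BS}, $\Aa'(U)$ is the usual space of harmonic cochains mod $p$. We write $\Aa_0(U)$ and $\Aa'_0(U)$ for the same spaces with coefficients in $\F_p$.

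Fix a finite set of places containing $v$ and $\infty$, outside of which $B$ is split and $U$ is maximal. Let $\mathbf{T}$ be the spherical Hecke algebra over $\Z$ away from this set. For a ring homomorphism $\phi:\mathbf{T}\to E$, the symbol $[\phi]$ denotes the eigenspace.

We use the following known result on the moduli of $\mathcal{D}$-elliptic sheaves attached to $B'$.

\begin{theorem}\label{thm:unif}
Let $m$ run over the multiples of $n$, and let $U$ run over the principal congruence subgroups of $H$ of nontrivial level. There are smooth projective varieties $X_{m,U}$ of dimension $r$ over $\K$, forming a tower with an action of $D^\times\times H$. There are equivariant isomorphisms of towers of rigid spaces
\begin{align}
(X_{m,U}\otimes C)^{\mathrm{an}}&\simeq B^\times\backslash(\M_m\times H/U),\label{eq:unifv}\\
(X_{m,U}\otimes C_\infty)^{\mathrm{an}}&\simeq B'^\times\backslash(\HH_\infty\times D^\times/I_m\times H/U).\label{eq:unifinf}
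\end{align}
\end{theorem}

The varieties are constructed in \cite[\S\S4--7]{LRS}. The isomorphism \eqref{eq:unifv} is due to Hausberger \cite[\S8]{Hau}. The isomorphism \eqref{eq:unifinf} is due to Blum and Stuhler \cite[Theorem 4.4.11]{BlS}; see also \cite[\S4.6]{Spi} and \cite{HX}.

In both quotients the group acts properly discontinuously and freely. Indeed, a point stabilizer is a finite subgroup of the unit group of a division algebra of characteristic $p$, so it has order prime to $p$. It also embeds in a pro-$p$ local factor of a conjugate of $U$. So forms on the quotients are the same as invariant forms.

\begin{theorem}\label{thm:lg}
For every compact open $U\subset H$ there is an isomorphism
\[
\JL(\Aa(U))\simeq\Aa'(U)
\]
that commutes with $D^\times$ and with the Hecke algebra of $U$. For every $\phi$ it induces an isomorphism $\JL(\Aa(U)[\phi])\simeq\Aa'(U)[\phi]$.
\end{theorem}

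\begin{proof}
First let $m$ and $U$ be as in Theorem \ref{thm:unif}. Fix an algebraic closure $\overline{\K}$, with embeddings into $C$ and $C_\infty$. Let
\[
V_{m,U}=\mathrm{H}^0(X_{m,U}\otimes\overline{\K},\Omega^r)^{\Car=1}.
\]
The fixed points of a $p^{-1}$-linear operator on a finite dimensional space over an algebraically closed field form a finite group. This group does not change under an algebraically closed extension of scalars. By GAGA, $V_{m,U}$ is therefore the group of logarithmic top forms on the space \eqref{eq:unifv}, and also on the space \eqref{eq:unifinf}.

If $Y$ is a profinite set, then $C^\infty(Y,\F_p)^\vee$ is the free profinite $\F_p$-vector space on $Y$. So an element of $\JL_m(\Aa_0(U))$ is a continuous map $\Phi:Y_U\to\Omega^r_{\log}(\M_m)$ with $\Phi(yg)=g^*\Phi(y)$ for all $g\in G$. By (D2), giving $\Phi$ is the same as giving the forms $\eta_h=\Phi(1,h)$ for $h\in H/U$, subject only to
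\[
\gamma^*\eta_{\gamma h}=\eta_h\qquad(\gamma\in B^\times).
\]
This is a $B^\times$-invariant logarithmic form on $\M_m\times H/U$. Hence \eqref{eq:unifv} gives $\JL_m(\Aa_0(U))\simeq V_{m,U}$.

The same reasoning applies to \eqref{eq:unifinf}. Combined with Corollary \ref{cor:levelzero} for the field $\K_\infty$, it gives
\[
V_{m,U}\simeq\Hom^{\cont}_{G_\infty}\bigl(C^\infty(Y'_U/I_m,\F_p)^\vee,\ \Omega^r_{\log}(\HH_\infty)\bigr)\simeq\Aa'_0(U)^{I_m}.
\]

Next we extend scalars. Choose an $\F_p$-basis of $E$. An element of $\JL_m(\Aa(U))$ is then a sequence in $\JL_m(\Aa_0(U))$ that tends to zero uniformly on $\Aa_0(U)^\vee$. The group $\JL_m(\Aa_0(U))$ is finite, so almost all terms vanish. Thus $\JL_m(\Aa(U))=\JL_m(\Aa_0(U))\otimes E$. Also $\Aa'(U)=\Aa'_0(U)\otimes E$, since $\St_\infty$ is finitely generated.

All of these isomorphisms respect the actions on the towers. In the limit we obtain an isomorphism of smooth representations of $D^\times\times H$,
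\[
\varinjlim_U\JL(\Aa(U))\simeq\varinjlim_U\Aa'(U).
\]
Since $\JL$ is left exact, taking invariants under an arbitrary compact open $U$ gives the first assertion. The eigenspace $\Aa(U)[\phi]$ is the intersection of the kernels of the operators $T-\phi(T)$, for $T\in\mathbf{T}$. The second assertion follows, as $\JL$ commutes with kernels and intersections.
\end{proof}

\begin{remark}
The Weil descent datum on the tower gives an action of the Weil group of $F$ on $\JL(\pi)$, commuting with $D^\times$. We do not study it here.
\end{remark}

\subsection{Hecke eigenspaces}
We now show that no nonzero eigenspace is lost. The method, lifting eigenvalues to types of growing depth, follows \cite{BD} and \cite{Sch}.

We need two local facts about complex representations. Let $j\ge1$ be prime to $n$. Let $\mathfrak{P}$ be the radical of the standard Iwahori order of $\mathrm{M}_n(F)$, with a generator $\Pi$ satisfying $\Pi^n=t$. Let $\psi$ be an additive character of $F$ that is trivial on $t\OO_F$ but not on $\OO_F$. Define a character of the pro-$p$ group $J_j=1+\mathfrak{P}^j$ by $\psi_j(1+x)=\psi(\mathrm{tr}(\Pi^{-j}x))$.
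\begin{itemize}
\item An irreducible representation of $G$ containing $\psi_j$ is supercuspidal of depth $j/n$ \cite{Car}.
\item Its Jacquet--Langlands transfer to $D^\times$ has the same depth \cite{ABPS}, and therefore has dimension at least $q^{(n-1)(j-1)/2}$ \cite[\S6]{Car}.
\end{itemize}

\begin{theorem}\label{thm:infinite}
If $\Aa(U)[\phi]\ne0$, then $\JL(\Aa(U)[\phi])$ is infinite dimensional.
\end{theorem}

\begin{proof}
Fix $j$ as above and an isomorphism $\overline{\Q}_p\simeq\mathbf{C}$. The group $J_j$ acts freely on $Y_U$. Indeed, a stabilizer is conjugate to a subgroup of $B^\times$ that is bounded away from $\infty$. By the product formula it is bounded at $\infty$ too, so it is finite. It is a $p$-group, so it is trivial.

Consequently the $\psi_j$-equivariant functions $Y_U\to\overline{\Z}_p$ form a free module of finite rank, whose reduction is $\Aa(U)^{J_j}$. The system $\phi$ occurs in this reduction, because $J_j$ is pro-$p$. By the Deligne--Serre lemma \cite[Lemme 6.11]{DS}, $\phi$ lifts to a system $\widetilde\phi$ occurring in the module. We obtain an automorphic representation $\xi$ of $B^\times$ with eigenvalues $\widetilde\phi$ and with nonzero $U$-invariants, such that $\xi_\infty$ is trivial and $\xi_v$ contains $\psi_j$.

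We apply the global Jacquet--Langlands correspondence of Badulescu and Roche \cite{BR} twice. The transfer of $\xi$ to $\GL_n$ is discrete and is supercuspidal at $v$, so it is cuspidal. Its component at $\infty$ is generic and transfers to the trivial representation, so it is Steinberg. It therefore transfers to an automorphic representation $\xi'$ of $B'^\times$. This $\xi'$ is Steinberg at $\infty$, it agrees with $\xi$ away from $v$ and $\infty$, and $\xi'_v$ is the transfer of $\xi_v$.

Hence $\Hom_{G_\infty}(\St_\infty,C^\infty(Y'_U,\overline{\Q}_p))$, formed with the integral Steinberg representation, contains a subspace $V$ of dimension $\dim\xi'_v$ on which $\mathbf{T}$ acts by $\widetilde\phi$. At a fixed level $I_m$, the ambient space consists of cycles on a finite quotient of copies of the building. The $\overline{\Z}_p$-valued cycles in $V$ form a saturated lattice, so their reduction embeds in $\Aa'(U)[\phi]$. Thus
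\[
\dim\Aa'(U)[\phi]\ge q^{(n-1)(j-1)/2}.
\]
Let $j$ tend to infinity and apply Theorem \ref{thm:lg}.
\end{proof}

\begin{corollary}\label{cor:ss}
A nonzero eigenspace $\Aa(U)[\phi]$ has no finite filtration whose graded pieces are irreducible, admissible and not supercuspidal.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:values}, the value of $\JL$ on each such piece has dimension at most one. Left exactness would then contradict Theorem \ref{thm:infinite}.
\end{proof}

\subsection{Realizing all extensions}
It remains to prove part (4) of the main theorem. We produce elements of $\Aa'(U)$ from apartments with compact image.

\begin{theorem}\label{thm:onto}
Every finite dimensional smooth representation $\rho$ of $D^\times$ over $E$ embeds in $\JL(\pi)$ for some admissible representation $\pi$ of $G$.
\end{theorem}

\begin{proof}
Take $\K=\F_q(t)$, and let $B'$ be ramified at $v$ and at one further place different from $\infty$. The representation $\rho$ factors through a finite quotient $\Delta$ of $D^\times$. So it embeds in a finite sum of copies of the regular representation of $\Delta$. By Theorem \ref{thm:lg}, it is enough to embed the regular representation over $\F_p$ in some $\Aa'_0(U)$.

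Put $\Gamma_U=B'^\times\cap U$, the intersection being taken in $H$. By \eqref{eq:BS} and extension by zero, $\Aa'_0(U)$ contains the space of functions $\Phi:\Delta\to Z_\infty$ with
\begin{equation}\label{eq:equiv}
\Phi(\gamma\delta)=\gamma\Phi(\delta)\qquad(\gamma\in\Gamma_U).
\end{equation}

By weak approximation, $B'$ has a maximal subfield $L$ in which $\infty$ splits completely. Let $A$ be the corresponding apartment of the building at $\infty$, and fix a chamber $c$ of $A$. The fundamental cycle $[A]\in Z_\infty$ is fixed by $L^\times$, which acts on $A$ by translations.

Start with any level $U_0$. Put $N=|\Delta|$, and let $\Theta$ be the group of elements of $\Gamma_{U_0}$ that are $N$th powers in $L^\times$. It maps trivially to $\Delta$. It has finite index in the group of units of $L$ away from $v$ and $\infty$. By Dirichlet's unit theorem, it has finitely many orbits on the chambers of $A$. The image of $\Gamma_{U_0}$ in $G_\infty$ is discrete, because $D^\times/F^\times$ is compact. So the stabilizer of a chamber in $\Gamma_{U_0}$ is finite modulo $\Theta\cap\K^\times$. It follows that for every chamber $c'$, the set
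\[
\Sigma(c')=\{\gamma\in\Gamma_{U_0}:c'\subset\gamma A\}
\]
is a finite union of cosets $\gamma\Theta$.

The subgroup $\Theta$ is closed in $\Gamma_{U_0}$ for the topology induced from $H$. Indeed, an element of its closure commutes with $L$, so it lies in $L$. It is an $N$th power in almost all completions of $L$. It is then an $N$th power in $L$ by the Grunwald--Wang theorem, which has no exceptional case for function fields \cite[Chapter X]{AT}. We can therefore choose an open subgroup $U\subset U_0$ that meets none of the nontrivial cosets in $\Sigma(c)$.

For a function $u:\Delta\to\F_p$, define
\[
\Phi_u(\delta)=\sum_{\gamma\in\Gamma_U/(\Theta\cap U)}u(\gamma^{-1}\delta)\,\gamma[A].
\]
The terms are well defined, and the sum is locally finite by the description of $\Sigma(c')$. So $\Phi_u(\delta)\in Z_\infty$. The function $\Phi_u$ satisfies \eqref{eq:equiv}, and $u\mapsto\Phi_u$ commutes with right translation by $\Delta$. By the choice of $U$, only the trivial coset contributes to the chamber $c$. Hence the coefficient of $c$ in $\Phi_u(\delta)$ is $\pm u(\delta)$, and $u\mapsto\Phi_u$ is injective.
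\end{proof}

\end{document}
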